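\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title[Level sets of Lyapunov exponents]{Level Sets of Lyapunov Exponents for Matrix Cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Lyapunov Exponents; Cocycles; Multifractal Analysis; Non-conformal Repellers}
\subjclass[2020]{37H15; 37D20; 37D35; 37C45}

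\begin{abstract}
We determine the entropy of every level set of the Lyapunov vector for an arbitrary H\"older matrix cocycle over a transitive expanding system, and in particular for every transitive $C^{1+\gamma}$ repeller. No domination, fiber bunching or irreducibility is assumed. The entropy is the limiting supremum of the entropies of ergodic measures with nearby exponents, and it is obtained from one concave function on a convex set by reordering coordinates. It follows that each exponent takes an interval of values on the ergodic measures. For generic cocycles over one-sided shifts the entropy spectrum is itself concave. Over two-sided shifts both the variational principle and the interval property can fail.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Lyapunov Exponents}

Let $f$ be a continuous map of a compact metric space $X$ and let $A:X\to GL(d,\C)$ be continuous. Real cocycles are a special case. We write
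$$A(x,n)=A(f^{n-1}x)\cdots A(fx)A(x),$$
and $s_1(g)\ge\dots\ge s_d(g)$ for the singular values of a matrix $g$.

\begin{Def}
The \emph{level set} of $\alpha\in\R^d$ is
$$E(\alpha)=\Big\{x\in X:\ \lim_{n\to\infty}\tfrac1n\log s_k(A(x,n))=\alpha_k\ \text{ for } 1\le k\le d\Big\}.$$
A point is \emph{regular} if it lies in some level set. Put $L=\{\alpha:E(\alpha)\neq\emptyset\}$. The \emph{entropy spectrum} is $h(\alpha)=\htop(E(\alpha))$, where $\htop$ is Bowen's entropy of subsets \cite{Bow73}. The entropy, supremum and maximum of the empty set are $-\infty$.
\end{Def}

By Oseledets' theorem, an ergodic measure $\mu$ is carried by one level set $E(\chi(\mu))$. We call $\chi(\mu)=(\chi_1(\mu),\dots,\chi_d(\mu))$ its \emph{Lyapunov vector}.

Tian \cite{Tian} showed that, for a H\"older cocycle over a system with exponential specification, the exponents fail to exist on a residual set as soon as two ergodic measures have different Lyapunov vectors; see also \cite{BPS}. The complementary problem is to find which vectors occur at regular points, and how large their level sets are. For Birkhoff averages this is classical \cite{FFW,BSS}. For non-conformal maps the lack of a general method was pointed out by Barreira and Gelfert \cite{BG11}, and it is one of the motivations given in \cite{Tian}. We solve the problem, in terms of entropy, for all H\"older cocycles over expanding systems.

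\subsection{Results}

A \emph{cover} of $(X,f)$ is a transitive one-sided subshift of finite type $(\Sigma,\sigma)$ with a finite-to-one H\"older surjection $\pi:\Sigma\to X$ such that $\pi\sigma=f\pi$. We call $(X,f)$ an \emph{expanding Markov system} if it has a cover. Markov partitions provide covers for expanding maps of compact connected manifolds and for transitive repellers \cite{Ru78}.

For $\beta\in\R^d$ let $\beta^\downarrow$ be its non-increasing rearrangement. For a convex set $K$, let $\partial K$ be its relative boundary.

\begin{Thm}\label{main}
Let $(X,f)$ be an expanding Markov system and let $A:X\to GL(d,\C)$ be H\"older continuous.
\begin{enumerate}
\item The set $L$ is the closure of the set of Lyapunov vectors of periodic orbits, and for every $\alpha\in\R^d$,
$$h(\alpha)=\lim_{\eps\to0}\ \sup\{h_\mu(f):\ \mu\text{ ergodic},\ |\chi(\mu)-\alpha|<\eps\}.$$
\item There are a compact convex set $K\subset\R^d$ and an upper semicontinuous concave function $H:K\to[0,\infty)$ such that, for every $\alpha\in\R^d$,
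$$h(\alpha)=\max\{H(\beta):\ \beta\in K,\ \beta^\downarrow=\alpha\}.$$
In particular $L=K^\downarrow$.
\item For every $\beta\in K\setminus\partial K$ there is an ergodic measure with Lyapunov vector $\beta^\downarrow$. For every $\alpha\in L\setminus(\partial K)^\downarrow$,
$$h(\alpha)=\sup\{h_\mu(f):\ \mu\text{ ergodic},\ \chi(\mu)=\alpha\}.$$
\end{enumerate}
\end{Thm}

\begin{Cor}\label{interval}
The set $L$ is compact, path connected, and a union of at most $d!$ convex sets. For each $k$, the set $\{\chi_k(\mu):\mu\text{ ergodic}\}$ is an interval.
\end{Cor}

The rearrangement cannot be omitted. For $A(x)=\operatorname{diag}(e^{x_0},e^{1/2})$ over $\{0,1\}^{\mathbb N}$, the set $L$ consists of two perpendicular segments.

\begin{Thm}\label{repeller}
Let $f$ be a $C^{1+\gamma}$ map of a Riemannian manifold and let $X$ be a transitive repeller of $f$. Then Theorem \ref{main} and Corollary \ref{interval} hold for the derivative cocycle $Df$ over $X$.
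\end{Thm}

Generically there is no rearrangement, and the usual Legendre formula holds.

\begin{Thm}\label{generic}
Let $\Sigma$ be a transitive one-sided subshift of finite type and fix a H\"older exponent. For $A$ in a residual subset of the space of H\"older maps $\Sigma\to GL(d,\R)$, one can take $K=L$ and $H=h|_L$ in Theorem \ref{main}. Thus $L$ is convex, and for all $\alpha\in\R^d$,
$$h(\alpha)=\inf_{q\in\R^d}\big(P(q)-\langle q,\alpha\rangle\big),\qquad\text{where}\quad P(q)=\sup_{\mu\text{ ergodic}}\big(h_\mu(\sigma)+\langle q,\chi(\mu)\rangle\big).$$
\end{Thm}

For $q_1\ge\dots\ge q_d$, the number $P(q)$ is the subadditive pressure of $s_1^{q_1}\cdots s_d^{q_d}$, by \cite{CFH}.

\begin{Rem}
Earlier results need additional structure. Barreira and Gelfert \cite{BG06} and Feng and Huang \cite{FH} treat the full Lyapunov vector under additivity hypotheses such as domination. For locally constant cocycles, Feng \cite{Feng} treats the top exponent in the irreducible case, and \cite{DGR,BJKR} treat dimension two. Park \cite{Park} proved that $L$ is closed and convex for fiber-bunched cocycles that are typical in the sense of Bonatti and Viana \cite{BV}. The closest result is that of Mohammadpour and Varandas \cite{MV}, which extends \cite{Moh}. They prove the Legendre formula, and a variational principle over invariant measures, for typical fiber-bunched cocycles and for $\alpha$ in the interior of $L$. Their applications concern bunched repellers. Theorem \ref{main} has neither hypothesis, and parts (1) and (2) include the boundary.

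Part (1) also extends, over expanding systems, Kalinin's periodic approximation theorem \cite{Kal} from typical points of ergodic measures to all regular points. Part (2) has a precedent in the theorem of Breuillard and Sert \cite{BS} that the joint spectrum of a set of matrices is, under suitable hypotheses, a folded convex body.
\end{Rem}

H\"older continuity is needed: Bochi \cite{Bochi} constructed a continuous cocycle over the doubling map with an isolated exponent. It is also essential that the cocycle depends only on the future.

\begin{Thm}\label{example}
There is a H\"older map $A:\{0,1,2\}^{\mathbb Z}\to SL(2,\R)$ such that the set of top exponents of ergodic measures is $\{0,\log4\}$, while $h(\log2,-\log2)\ge\log 2$.
\end{Thm}

\begin{Rem}
A fiber-bunched cocycle over a two-sided subshift of finite type is H\"older cohomologous to one that depends only on the future \cite{BV}. So Theorem \ref{main} does hold for all fiber-bunched cocycles over transitive two-sided subshifts of finite type, typical or not.
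\end{Rem}

Two difficulties have to be overcome. A regular point need not return to any Pesin set, so the closing arguments of \cite{Kal,CPZ} do not apply to it. Also, without bunching there is no unstable holonomy and no bounded distortion. In both cases we replace vectors by H\"older vector-valued functions of the future. A dimension count for such functions closes every regular orbit (Section \ref{sec-closing}). A H\"older version of Zimmer's algebraic hull \cite{Zim} then reduces the gluing of orbits to irreducible cocycles (Section \ref{sec-hull}), where connecting words can be used as in \cite{Feng}.

\section{Covers and Regular Orbits}

\subsection{Covers}

\begin{Lem}\label{cover}
Let $\pi:\Sigma\to X$ be a cover. Then $\htop(\pi^{-1}Z)=\htop(Z)$ for all $Z\subset X$.
\end{Lem}

\begin{proof}
Factor maps do not increase entropy. For the converse we use Bowen's argument \cite{Bow71}. Fix $\eps>0$. Since fibers are finite, each $y\in X$ has a neighborhood whose preimage is covered by at most $e^{\eps m(y)}$ cylinders of some length $m(y)\ge1$. Take a finite subcover, and let $\delta$ be so small that each $\delta$-ball lies in one of its members. Following an orbit in steps of length $m(\cdot)$, we see that the preimage of a Bowen ball $B_n(y,\delta)$ is covered by at most $\mathrm{const}\cdot e^{\eps n}$ cylinders of length $n$. Hence $\htop(\pi^{-1}Z)\le\htop(Z)+\eps$.
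\end{proof}

The map $\pi$ sends ergodic measures onto ergodic measures and preserves their entropy \cite{LW}. It also sends periodic orbits onto periodic orbits. So in Theorem \ref{main} we may replace $A$ by $A\circ\pi$. We may also replace it by a \emph{H\"older cohomologous} cocycle $Q(\sigma x)^{-1}A(x)Q(x)$, with $Q:\Sigma\to GL(d,\C)$ H\"older. From now on $X=\Sigma$.

\subsection{Words and H\"older Functions}

Write $x[i,j)=x_i\dots x_{j-1}$, and let $[w]$ be the cylinder of a word $w$. Let $\theta\in(0,1)$. For a function $\varphi$ on $\Sigma$ with values in a normed space, $\|\varphi\|_\theta$ is the sum of $\|\varphi\|_\infty$ and the least $C$ such that $|\varphi(x)-\varphi(y)|\le C\theta^n$ whenever $x[0,n)=y[0,n)$. We always take $\theta$ so that the cocycles under discussion have finite norm.

Let $B:\Sigma\to GL(V)$ be such a cocycle, with $V$ a Hermitian space. For a word $w$ and $\varphi:\Sigma\to V$ put
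$$B_w(z)=B(wz,|w|),\qquad \cL_w\varphi(z)=B_w(z)\varphi(wz)\qquad\text{if } wz\in\Sigma,$$
and let both be zero otherwise. Then $\cL_{ww'}=\cL_{w'}\cL_w$, so $\|\cL_w\varphi\|_\theta\le e^{C|w|}\|\varphi\|_\theta$. Also $\|B_{ww'}\|_\infty\le\|B_w\|_\infty\|B_{w'}\|_\infty$.

\subsection{Estimates along Regular Orbits}

\begin{Lem}\label{regular}
Let $x\in E(\alpha)$ and $\Delta=\operatorname{diag}(e^{\alpha_1},\dots,e^{\alpha_d})$. There are matrices $P_n$ with $\log\|P_n^{\pm1}\|=o(n)$ and $A(\sigma^ix,j-i)=P_j\Delta^{j-i}P_i^{-1}$ for all $0\le i\le j$.
\end{Lem}

\begin{proof}
By the deterministic form of Oseledets' theorem \cite[Proposition 1.3]{Ru79}, there is a basis $u_1,\dots,u_d$ with $\frac1n\log|A(x,n)u_k|\to\alpha_k$. Let $P_n$ have the columns $e^{-n\alpha_k}A(x,n)u_k$. These have norm $e^{o(n)}$, and $|\det P_n|=e^{o(n)}$.
\end{proof}

\begin{Lem}\label{stable}
Given $B$ and $\lambda\in\R$, there is $C$ with the following property. Let $m\ge1$ and suppose that $\|B(\sigma^iy,j-i)\|\le e^{\lambda(j-i)+m}$ for all $0\le i\le j\le n$. Then $w=y[0,n)$ satisfies $\|B_w\|_\theta\le e^{\lambda n+Cm}$.
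\end{Lem}

\begin{proof}
Rescale so that $\lambda=0$. Let $y'\in[w]$ and $\delta_k=\|B(\sigma^ky')-B(\sigma^ky)\|\le\|B\|_\theta\theta^{n-k}$. Choose $r\le Cm$ with $e^m\|B\|_\theta\sum_{t>r}\theta^t\le1$. For $i\le j\le n-r$, expanding the product gives
$$\|B(\sigma^iy',j-i)\|\le e^m\prod_{i\le k<j}(1+e^m\delta_k)\le e^{m+1}.$$
The last $r$ factors contribute at most $e^{Cm}$, so $\|B(\sigma^iy',j-i)\|\le e^{Cm}$ for all $i\le j\le n$. If $z,z'$ agree in $t\ge1$ symbols, telescoping now gives $\|B_w(z)-B_w(z')\|\le e^{2Cm}\|B\|_\theta\sum_{k\ge1}\theta^{k+t}$.
\end{proof}

Consequently, if $x$ is regular for $B$ with top exponent $\lambda$, then
\begin{equation}\label{supnorm}
\tfrac1n\log\|B_{x[0,n)}\|_\infty\to\lambda .
\end{equation}

\section{Closing of Regular Orbits}\label{sec-closing}

\subsection{A Connecting Lemma}

The next lemma will join a late point of an orbit to an earlier one without losing growth. Its proof is a quantitative triangular independence argument, similar to that used for skew families of sets \cite{Fra}.

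\begin{Lem}\label{connect}
Let $D=\dim V$. There is $C=C(B)$ with the following property. Let $m\ge1$, and for $1\le i\le D+1$ let $y_i\in\Sigma$, $\ell_i\in V^*$ and $\varphi_i:\Sigma\to V$ satisfy
$$|\ell_i|\le e^m,\qquad\|\varphi_i\|_\theta\le e^m,\qquad \ell_i(\varphi_i(y_i))=1.$$
Then there are $i<j$ and a word $c$ with $|c|\le Cm$ and $|\ell_i(\cL_c\varphi_j(y_i))|\ge e^{-Cm}$.
\end{Lem}

\begin{proof}
We proceed by induction on $k=0,1,\dots,D$, with $i=D+1-k$. All constants depend only on $B$ and $k$. Suppose that we have $\psi_1,\dots,\psi_k$, each of the form $\cL_c\varphi_j$ with $j>i$ and $|c|\le C_km$, such that $\Psi=\psi_1\wedge\dots\wedge\psi_k$ satisfies
$$|\Psi(y_i)|\ge e^{-C_km}.$$
For $k=0$ this holds with $\Psi=1$. Note that $\|\psi_r\|_\theta\le e^{C'm}$ for some $C'$.

Let $C''$ be large. If $|\ell_i(\psi_r(y_i))|\ge e^{-C''m}$ for some $r$, the lemma is proved. Otherwise, contraction with $\ell_i$ gives, at the point $y_i$,
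$$\iota_{\ell_i}(\varphi_i\wedge\Psi)=\Psi-\varphi_i\wedge\iota_{\ell_i}\Psi,\qquad|\varphi_i\wedge\iota_{\ell_i}\Psi|\le k\,e^{(1+kC'-C'')m}\le\tfrac12e^{-C_km}.$$
Hence $|(\varphi_i\wedge\Psi)(y_i)|\ge\frac12e^{-(C_k+1)m}$. This is impossible if $k=D$, so $k<D$ and $i\ge2$.

By the H\"older bounds, $|\varphi_i\wedge\Psi|\ge\frac14e^{-(C_k+1)m}$ on a cylinder $[c_0]\ni y_i$ with $|c_0|=O(m)$. By transitivity, $c_0$ extends to a word $c'$ of length $O(m)$ with $c'y_{i-1}\in\Sigma$. The wedge product of $\cL_{c'}\varphi_i,\cL_{c'}\psi_1,\dots,\cL_{c'}\psi_k$ at $y_{i-1}$ equals
$$\wedge^{k+1}B(c'y_{i-1},|c'|)\,(\varphi_i\wedge\Psi)(c'y_{i-1}).$$
Since $B$ is invertible, its norm is at least $e^{-C_{k+1}m}$. These $k+1$ functions satisfy the hypothesis for $k+1$. So the procedure ends with the desired conclusion.
\end{proof}

\subsection{Horseshoes}

\begin{Thm}\label{closing}
Let $E(\alpha)\ne\emptyset$ and $\eps>0$. There is a compact invariant set $\Lambda\subset\Sigma$, containing a periodic orbit, such that $\htop(\Lambda)\ge h(\alpha)-\eps$ and $|\chi(\mu)-\alpha|<\eps$ for every ergodic $\mu$ on $\Lambda$.
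\end{Thm}

\begin{proof}
In this proof $C$ denotes constants that depend only on $\Sigma$, $A$ and $\alpha$. Put $a_k=\alpha_1+\dots+\alpha_k$ and $S=\{k<d:\alpha_k>\alpha_{k+1}\}\cup\{d\}$. Define
$$B=\bigotimes_{k\in S}e^{-a_k}\wedge^kA,$$
acting on a space of dimension $D$. For each $x\in E(\alpha)$ choose matrices $P_n$ as in Lemma \ref{regular}. They induce matrices $Q_n$ with $B(\sigma^ix,j-i)=Q_j\Delta_B^{j-i}Q_i^{-1}$. Here $\Delta_B$ is diagonal, fixes one basis vector $e$, and has all other entries less than $1$. Put $u(t)=Q_te$ and $\ell(t)=e^*Q_t^{-1}$.

Choose a small $\eta>0$, and then $\delta>0$ much smaller than $\eta^D$. Let $Y_{N_0}$ be the set of $x\in E(\alpha)$ such that $\max_{n\le N}\|P_n^{\pm1}\|\le e^{\delta N}$ for all $N\ge N_0$. These sets increase to $E(\alpha)$. Put $s=\max(h(\alpha)-\eps/2,0)$. By countable stability of entropy we can fix a nonempty $Y=Y_{N_0}$ with $\htop(Y)>s$, or with $s=0$. Take $N$ so large that every cover of $Y$ by cylinders $[v]$ with $|v|\ge\eta^DN$ satisfies
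\begin{equation}\label{bowen}
\textstyle\sum_v e^{-s|v|}\ge1.
\end{equation}
Put $m=\delta N$ and $t_i=\lfloor\eta^{D+1-i}N\rfloor$ for $1\le i\le D+1$. We may assume that $N\geq N_0$, that $m\ge1$, and that $t_j-t_i\ge\eta^DN$ and $t_i\le2\eta t_j$ for $i<j$.

\smallskip
\emph{Step 1: closing one orbit.} Let $x\in Y$. By Lemma \ref{stable}, every subword $v$ of $x[0,N)$ satisfies
\begin{equation}\label{subword}
\|B_v\|_\theta\le e^{Cm},\qquad\|(\wedge^kA)_v\|_\infty\le e^{a_k|v|+Cm}\quad(1\le k\le d).
\end{equation}
Put $y_i=\sigma^{t_i}x$, $\ell_i=\ell(t_i)$ and $\varphi_i=B_{x[0,t_i)}u(0)$. Then $\varphi_i(y_i)=u(t_i)$, so $\ell_i(\varphi_i(y_i))=1$. Lemma \ref{connect}, with $Cm$ in place of $m$, gives $i<j$ and a word $c$. Put
$$w=x[t_i,t_j),\qquad W=wc,\qquad\ell=\ell_i,\qquad\psi=\cL_c\varphi_j.$$

We claim that $B_w$ is close to the rank one map $\varphi_j\otimes\ell$. Both vanish at $z$ if $wz\notin\Sigma$, so let $wz\in\Sigma$. We have $\varphi_j(z)=B_w(z)\varphi_i(wz)$, and $wz$ agrees with $y_i$ in $|w|$ symbols. Hence
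$$|B_w(z)u(t_i)-\varphi_j(z)|\le e^{Cm}\theta^{|w|}.$$
Next split $w=w'w''$ into halves. Then $B_w(z)=B_{w''}(z)B_{w'}(w''z)$, and $B_{w'}(w''z)$ is within $e^{Cm}\theta^{|w''|}$ of $B(y_i,|w'|)$. Moreover
$$B(y_i,|w'|)\big(I-u(t_i)\otimes\ell\big)=Q_{t_i+|w'|}\Delta_B^{|w'|}(I-e\otimes e^*)Q_{t_i}^{-1}.$$
Together these give $\|B_w-\varphi_j\otimes\ell\|_\infty\le e^{Cm-\gamma|w|}$, with $\gamma>0$ depending only on $\alpha$ and $\theta$.

Thus there is $M=e^{Cm}$, the same for all $x\in Y$, such that
\begin{equation}\label{rankone}
|\ell|\le M,\quad\|\psi\|_\theta\le M,\quad|\ell(\psi(y_i))|\ge M^{-1},\quad\|B_W-\psi\otimes\ell\|_\infty\le\rho,
\end{equation}
where $\rho=Me^{-\gamma\eta^DN}$. By the choice of $\delta$, we have $32M^4\rho\le1$.

\smallskip
\emph{Step 2: many words of the same type.} Choose $r\le Cm$ with $\theta^r\le M^{-3}/4$; then $r\le|w|$. Partition the ball $\{|\ell|\le M\}$ into at most $e^{Cm}$ cells of diameter at most $M^{-3}/4$. The \emph{type} of $x$ consists of $i$, $j$, $c$, the first $r$ symbols of $w$, and the cell containing $\ell$. There are at most $e^{Cm}$ types.

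The cylinders $[x[0,t_j)]$, with $j$ depending on $x$, cover $Y$. By \eqref{bowen}, some type yields at least $e^{st_j-Cm}$ different words $x[0,t_j)$. It therefore yields a nonempty set $\Gamma$ of at least $e^{st_j-Cm-Ct_i}$ different words $W$. They have a common length $n$ with $\eta^DN\le n\le t_j+Cm$. Hence
\begin{equation}\label{count}
\tfrac1n\log\#\Gamma\ge s-C\eta-C\delta\eta^{-D}.
\end{equation}
For each $W\in\Gamma$ choose one point of this type that produces it, and denote its data by $\ell_W,\psi_W$. From \eqref{rankone} and the definition of type,
\begin{equation}\label{pairing}
|\ell_{W'}(\psi_W(z))|\ge\frac1{2M}\qquad\text{for all } W,W'\in\Gamma\text{ and } z\in[W'].
\end{equation}
In particular $\psi_W(z)\ne0$, so $Wz\in\Sigma$. Thus the words of $\Gamma$ can be concatenated freely. Let $\Lambda$ consist of all infinite concatenations and their shifts. It is compact and invariant, contains a periodic orbit, and has entropy at least $\frac1n\log\#\Gamma$.

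\smallskip
\emph{Step 3: exponents on $\Lambda$.} Let $W,W'\in\Gamma$ and $z\in[W']$. Suppose that $|v|\le8M^2|\ell_W(v)|$, and put $v'=B_W(z)v$. By \eqref{rankone}, \eqref{pairing} and $32M^4\rho\le1$,
$$|v'|\le2M|\ell_W(v)|,\qquad|\ell_{W'}(v')|\ge\Big(\frac1{2M}-8M^3\rho\Big)|\ell_W(v)|\ge\frac{|\ell_W(v)|}{4M}.$$
Hence $|v'|\le8M^2|\ell_{W'}(v')|$, and the estimate can be iterated along any concatenation. By \eqref{pairing} there is a nonzero starting vector. So, for ergodic $\mu$ on $\Lambda$, the top exponent of $B$ is at least $-Cm/n$.

Put $b_k=\chi_1(\mu)+\dots+\chi_k(\mu)$. We have just shown that $\sum_{k\in S}(b_k-a_k)\ge-Cm/n$. By \eqref{subword} and $|c|\le Cm$, we also have $b_k-a_k\le Cm/n$ for all $k$. Hence $|b_k-a_k|\le Cm/n$ for $k\in S$. Between consecutive elements of $\{0\}\cup S$, the sequence $a_k$ is affine and $b_k$ is concave. So the same bound holds for all $k$, and $|\chi(\mu)-\alpha|\le C\delta\eta^{-D}$. With \eqref{count}, this proves the theorem.
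\end{proof}

\section{Algebraic Hull \& Orbits with Prescribed Exponents}\label{sec-hull}

\subsection{The H\"older Algebraic Hull}

A subbundle $U$ is \emph{invariant} under $B$ if $B(y)U(y)=U(\sigma y)$ for all $y$. We call $B$ \emph{irreducible} if it has no invariant H\"older subbundle, of any exponent, other than $0$ and $V$. We will use that the iterated preimages of any point are dense in $\Sigma$.

\begin{Lem}\label{bundle}
Let $U(y)$ be the span of the values at $y$ of a family of H\"older functions $\Sigma\to V$. If $B(y)U(y)\subset U(\sigma y)$ for all $y$, then $U$ is an invariant H\"older subbundle.
\end{Lem}

\begin{proof}
The function $\dim U$ is lower semicontinuous, so it is maximal on a nonempty open set. It does not decrease along orbits, and every point has an iterated preimage in that set. Hence it is constant, and $U$ has local H\"older frames.
\end{proof}

\begin{Lem}\label{hull}
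After passing to a cover and to a H\"older cohomologous cocycle, $A$ takes values in a connected algebraic group $G\subset GL(d,\C)$ such that $\rho\circ A$ is irreducible for every irreducible rational representation $\rho$ of $G$.
\end{Lem}

\begin{proof}
Among all covers, cohomologous cocycles, and algebraic groups $G$ containing their values, choose one with $\dim G$ minimal.

We can arrange that $G$ is connected. The image $a(x)$ of $A(x)$ in the finite group $G/G^\circ$ is locally constant. After recoding it depends only on $x_0$. Then $(x,\xi)\mapsto(\sigma x,a(x)\xi)$ is a subshift of finite type on $\Sigma\times G/G^\circ$. Every path in the graph of $\Sigma$ lifts from every vertex above its start. So a strongly connected component without outgoing edges is a cover of $\Sigma$. If $\xi\mapsto g_\xi\in G$ is a choice of coset representatives, then $g_{a(x)\xi}^{-1}A(x)g_\xi\in G^\circ$.

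Now let $U$ be an invariant H\"older subbundle for $\rho\circ A$. At every iterated preimage of $x$, the fiber of $U$ lies in the $G$-orbit of $U(x)$ in the Grassmannian. By density, every $U(y)$ lies in the closure of this orbit, and the same holds with $x$ and $y$ exchanged. Orbits of algebraic groups are locally closed \cite{Borel}, so all fibers lie in one orbit $G\cdot U_0$.

This orbit is an embedded submanifold, and $G\to G\cdot U_0$ has smooth local sections. Since $\Sigma$ is totally disconnected, there is a H\"older map $Q:\Sigma\to G$ with $U(x)=\rho(Q(x))U_0$. Then $Q(\sigma x)^{-1}A(x)Q(x)$ lies in the stabilizer of $U_0$. By minimality and connectedness, this stabilizer is $G$. As $\rho$ is irreducible, $U_0$ is $0$ or the whole space.
\end{proof}

\begin{Lem}\label{compact}
Let $B$ be irreducible and $l\geq1$. There are $c_0>0$ and a finite set $\mathcal C$ of words with the following property. If $\|\varphi\|_\infty=1$, $\|\varphi\|_\theta\le l$, $y\in\Sigma$ and $v\in V^*$, then $|v(\cL_c\varphi(y))|\ge c_0|v|$ for some $c\in\mathcal C$.
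\end{Lem}

\begin{proof}
We have $B(y)\cL_c\varphi(y)=\cL_{cy_0}\varphi(\sigma y)$. By Lemma \ref{bundle} and irreducibility, the vectors $\cL_c\varphi(y)$ span $V$ for every $y$. So for $|v|=1$ some $v(\cL_c\varphi(y))$ is nonzero. This expression is continuous in $(\varphi,y,v)$, with the uniform topology on $\varphi$. These triples form a compact set, by the Arzel\`a--Ascoli theorem.
\end{proof}

\subsection{Labelled Exponents}

For the rest of this section $A$ and $G$ are as in Lemma \ref{hull}. Let $R$ be the quotient of $G$ by its unipotent radical. Every irreducible representation of $G$ factors through $R$, and we write $A$ also for the image of $A$ in $R$. We recall standard facts on the connected reductive group $R$; see \cite{Borel,BQ}.

Fix a maximal compact subgroup $R_c$, a Cartan subspace $\fa$ and a closed Weyl chamber $\fa^+$. Give each representation an $R_c$-invariant Hermitian product. The Cartan projection $\kappa:R\to\fa^+$ has the property that the singular values of $g$ in a representation are the numbers $e^{\omega(\kappa(g))}$, where $\omega$ runs over its weights with multiplicity. For a dominant weight $\lambda$, let $\rho_\lambda$ be the irreducible representation with highest weight $\lambda$. Let $e_\lambda^*$ be the unit covector dual to its highest weight vector. The Iwasawa decomposition $g=n^-\exp(F(g))k$, with $k\in R_c$, defines $F:R\to\fa$, and
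\begin{equation}\label{norms}
\|\rho_\lambda(g)\|=e^{\lambda(\kappa(g))},\qquad|e_\lambda^*\circ\rho_\lambda(g)|=e^{\lambda(F(g))}.
\end{equation}
In particular
\begin{equation}\label{Fkappa}
\lambda\big(F(gg')-F(g)\big)\le\lambda(\kappa(g')).
\end{equation}

Fix dominant weights $\lambda_1,\dots,\lambda_r$ that form a basis of $\fa^*$. Put $\lambda_0=\lambda_1+\dots+\lambda_r$ and $B_i=\rho_{\lambda_i}\circ A$. A maximal torus of $G$ maps isomorphically onto one of $R$, and it acts faithfully on $\C^d$. We use its $d$ weights on $\C^d$ as coordinates, and so identify $\fa$ with a subspace of $\R^d$.

\begin{Lem}\label{label}
Suppose that $\kappa(A(x,n))/n\to b$. For every rational representation $\tau$ of $G$, the sequence $\frac1n\log\|\tau(A(x,n))\|$ converges to the largest value at $b$ of a weight of $\tau$. In particular $x\in E(b^\downarrow)$.
\end{Lem}

\begin{proof}
Call this value $\lambda$. In a basis adapted to a composition series, $\tau\circ A$ is block triangular, and its diagonal part $T$ comes from a representation of $R$. So $x$ is regular for $T$ with top exponent $\lambda$, which gives the lower bound. By Lemma \ref{regular}, $\|T(\sigma^ix,j-i)\|\le e^{\lambda(j-i)+o(n)}$ for $i\le j\le n$.

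Expand $\tau(A(x,n))$ into products of diagonal and off-diagonal factors. A nonzero term has fewer than $\dim\tau$ off-diagonal factors. So there are polynomially many nonzero terms, each of norm at most $e^{\lambda n+o(n)}$. For the last assertion take $\tau=\wedge^k$, whose weights are the sums of $k$ distinct coordinates.
\end{proof}

Let $\mu$ be ergodic. By Kingman's theorem for $B_1,\dots,B_r$, the sequence $\kappa(A(x,n))/n$ converges almost everywhere to a vector $\kappa(\mu)\in\fa^+$. Lemma \ref{label} gives
$$\chi(\mu)=\kappa(\mu)^\downarrow.$$
Let $\cK$ be the closed convex hull of $\{(\kappa(\mu),t):\mu\text{ ergodic},\ 0\le t\le h_\mu(\sigma)\}$. It is compact. Let $K\subset\fa^+$ be its projection, and put $H(b)=\max\{t:(b,t)\in\cK\}$. Then $H$ is concave and upper semicontinuous.

\subsection{Building Blocks}

We construct orbits from right to left. A \emph{state} is a pair $(y,g)\in\Sigma\times R$. Prepending a word $W$ with $Wy\in\Sigma$ leads to the state $(Wy,\,gA(Wy,|W|))$.

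\begin{Prop}\label{blocks}
Let $(b,t)\in\cK$ and $\eps>0$. There is $N\ge1/\eps$ such that for every state $(y,g)$ there is a set $\Gamma(y,g)$ of at least $e^{(t-\eps)N}$ words, of a common length in $[N,(1+\eps)N]$, each of which satisfies $Wy\in\Sigma$ and
\begin{gather}
|F(gA(Wy,|W|))-F(g)-Nb|\le\eps N,\label{blockF}\\
\log\|(B_i)_W\|_\infty\le(\lambda_i(b)+\eps)N\qquad(1\le i\le r).\label{blockB}
\end{gather}
\end{Prop}

\begin{proof}
The set of pairs $(b,t)$ with this property for all $\eps$ is closed, and it is preserved when $t$ decreases. It is also convex. Given two such pairs, with lengths $N$ and $N'$, prepend $N'$ blocks of the first kind and then $N$ blocks of the second. Different choices give different words, as one sees by reading from the right. Keeping the most frequent total length loses a factor of at most $1+2\eps NN'\le e^{2\eps NN'}$. This gives the property for the midpoint, with $2\eps$ in place of $\eps$.

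It remains to treat $(b,t)=(\kappa(\mu),h_\mu(\sigma))$ with $\mu$ ergodic. Put $B=B_0$, $\chi=\lambda_0(b)$ and $\mathsf s(w)=\|B_w\|_\infty$. Fix $\xi>0$ with $\theta e^{2\xi}<1$. We work on the natural extension of $\mu$.

By \eqref{supnorm}, for almost every $x$ the sequence $\log\mathsf s(x[0,n))-(\chi-\xi)n$ is asymptotic to $\xi n$. Its increments are bounded above by a constant $C_1$. Therefore the times $n$ at which it equals its running maximum have lower density at least $\xi/C_1$; this is Pliss' argument. At these times,
\begin{equation}\label{pliss}
\mathsf s(x[0,n-k))\le e^{-(\chi-\xi)k}\,\mathsf s(x[0,n))\qquad(0\le k\le n).
\end{equation}
By Kingman's theorem for $\sigma^{-1}$, we have $\frac1k\log\mathsf s(x[-k,0))\to\chi$ almost everywhere. So, by Birkhoff's theorem, there is $l_0$ such that for almost every $x$ the condition
\begin{equation}\label{suffix}
\mathsf s(x[n-k,n))\le l_0e^{(\chi+\xi)k}\qquad(0\le k\le n)
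\end{equation}
holds for a set of $n$ of lower density greater than $1-\xi/C_1$. Thus both conditions hold for infinitely many $n$.

For such $n$ let $w=x[0,n)$. If $z,z'$ agree in $j\ge1$ symbols, telescoping gives
\begin{align*}
\|B_w(z)-B_w(z')\|&\le\sum_{k=1}^n\mathsf s(x[n-k+1,n))\,\|B\|_\theta\theta^{k+j}\,\mathsf s(x[0,n-k))\\
&\le\mathrm{const}\cdot\theta^j\,\mathsf s(w)\sum_{k\ge1}(\theta e^{2\xi})^k.
\end{align*}
So $\|B_w\|_\theta\le l\,\mathsf s(w)$, with $l$ independent of $x$ and $n$.

Let $\eps'>0$. Call a word $w$ of length $n$ \emph{good} if it satisfies this last inequality and
$$\mu[w]\le e^{-(t-\eps')n},\qquad\big|\log\|(B_i)_w\|_\infty-n\lambda_i(b)\big|\le\eps'n\quad(0\le i\le r).$$
By \eqref{supnorm} and the Shannon--McMillan--Breiman theorem, almost every $x$ has infinitely many good prefixes. By the Borel--Cantelli lemma, there are arbitrarily large $N$ for which the good words of length $N$ have total measure at least $N^{-2}$. There are then at least $N^{-2}e^{(t-\eps')N}$ of them.

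Fix such a word $w$ and a state $(y,g)$. Choose a unit vector $u$ with $\|B_wu\|_\infty=\mathsf s(w)$. The cocycle $B$ is irreducible, so we can apply Lemma \ref{compact} to $\varphi=B_wu/\mathsf s(w)$ and $v=e_{\lambda_0}^*\circ\rho_{\lambda_0}(g)$. We get $c\in\mathcal C$ such that $W=wc$ satisfies $Wy\in\Sigma$ and $|v\circ B(Wy,|W|)|\ge c_0\,\mathsf s(w)|v|$. The set $\mathcal C$ and the constant $c_0$ do not depend on $N$.

Put $a=F(gA(Wy,|W|))-F(g)$. For large $N$, \eqref{norms} and \eqref{Fkappa} give
$$\lambda_0(a)\ge(\lambda_0(b)-2\eps')N,\qquad\lambda_i(a)\le\log\|(B_i)_W\|_\infty\le(\lambda_i(b)+2\eps')N\quad(1\le i\le r).$$
Since $\lambda_0$ is the sum of the basis $\lambda_1,\dots,\lambda_r$, we get $|a-Nb|\le C\eps'N$. Finally, take $\eps'$ much smaller than $\eps$ and keep the words $W$ with the most frequent $c$.
\end{proof}

\subsection{Level Sets and Ergodic Measures}

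\begin{Prop}\label{lower}
For every $b\in K$ we have $h(b^\downarrow)\ge H(b)$.
\end{Prop}

\begin{proof}
Put $t=H(b)$. Apply Proposition \ref{blocks} with $\eps=1,\frac12,\frac13,\dots$, and repeat each outcome sufficiently often. We obtain a sequence $(\eps_j,N_j,\Gamma_j)$ with $\eps_j\to0$ and $N_{j+1}=o(N_1+\dots+N_j)$.

Fix a state $(y,g)$ and an integer $J$. Prepend words $W_J,W_{J-1},\dots,W_1$ in this order, choosing $W_j$ uniformly from the set $\Gamma_j$ of the current state. Let $\nu_J$ be the law of $x=W_1\dots W_Jy$.

Let $I\le J$ and $T_I=|W_1\dots W_I|$. We bound $\lambda_i(\kappa(A(x,T_I)))$ from above by \eqref{blockB}, and from below by \eqref{Fkappa} and \eqref{blockF}. This gives
$$|\kappa(A(x,T_I))-T_Ib|\le C\sum_{j\le I}\eps_jN_j.$$
The sequence $\kappa(A(x,n))$ has bounded increments. Hence $|\kappa(A(x,n))/n-b|\le\delta_n$ for all $n\le N_1+\dots+N_J$, where $\delta_n\to0$ does not depend on $J$ or $x$. These conditions are closed. By Lemma \ref{label}, any weak limit $\nu$ of the measures $\nu_J$ is supported in $E(b^\downarrow)$.

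Let $v$ be a word of length $n$, and let $I$ be maximal with $\sum_{j\le I}(1+\eps_j)N_j\le n$. If $J\geq I$ and $x\in[v]$, then $W_1,\dots,W_I$ are determined by their lengths. Therefore
$$\nu_J[v]\le\prod_{j\le I}(1+\eps_jN_j)\,e^{-(t-\eps_j)N_j}\le e^{-tn+o(n)}.$$
The same bound holds for $\nu$. The mass distribution principle gives $h(b^\downarrow)\ge t$.
\end{proof}

To obtain exact exponents for ergodic measures, we choose each block so as to correct the error accumulated so far. For Birkhoff averages, a related control appears in \cite{BBD}.

\begin{Prop}\label{exact}
If $b\in K\setminus\partial K$, then $\sup\{h_\mu(\sigma):\mu\text{ ergodic},\ \kappa(\mu)=b\}=H(b)$.
\end{Prop}

\begin{proof}
The inequality $\le$ holds by definition. Let $\fw$ be the linear span of $K-b$. If $\fw=0$ there is nothing more to prove.

Let $\Theta$ be the set of simple roots that vanish on $K$. Since $K\subset\fa^+$ and $b\notin\partial K$, the other simple roots are positive at $b$. The space $\fa$ is the direct sum of the common kernel of $\Theta$, which contains $\fw$, and the span of the coroots of $\Theta$. The dominant weights vanishing on these coroots span their annihilator. So there is a linear projection $\pr:\fa\to\fw$ whose coordinates are linear combinations of finitely many such weights $\nu_1,\dots,\nu_p$.

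Every weight of $\rho_{\nu_i}$ other than the highest is obtained from $\nu_i$ by subtracting simple roots, at least one of which is outside $\Theta$. Hence there is $\gamma>0$ such that
\begin{equation}\label{gap}
\begin{gathered}
\text{if $\kappa(\mu)$ is close to $b$, every exponent of $\rho_{\nu_i}\circ A$ for $\mu$}\\
\text{either equals $\nu_i(\kappa(\mu))$ or is less than $\nu_i(\kappa(\mu))-\gamma$.}
\end{gathered}
\end{equation}

Let $t=0$ if $H(b)=0$, and otherwise let $0\le t<H(b)$ be arbitrary. Let $\eta>0$ be small, and let $b'$ range over the points $b\pm\eta e_k$, where $(e_k)$ is an orthonormal basis of $\fw$. A concave function is continuous on the relative interior of its domain, so $(b',t)\in\cK$. Apply Proposition \ref{blocks} to these pairs, with $\eps$ much smaller than $\eta$.

Start from any state $(y,g)$. Suppose that words of total length $T$ have been prepended, leading to a state $(y',g')$, and put
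$$\zeta=\pr(F(g')-F(g)-Tb).$$
Choose $b'$ with $\langle\zeta,b'-b\rangle\le-\eta|\zeta|/\sqrt{\dim\fw}$, and prepend a uniformly random word from the corresponding set $\Gamma(y',g')$. By \eqref{blockF}, $\zeta$ changes by $N(b'-b)+O(\eps N)$, where $N$ is the length attached to $b'$. So $|\zeta|$ decreases whenever it exceeds a fixed constant, and $\zeta$ stays bounded.

Let $(x,g_0)$ be any state reached in this way, after total length $T$, and put $g_n=g_0A(x,n)^{-1}$. There are $M$ independent of $T$, and $C$ independent also of $\eta$ and $\eps$, such that for $0\le i\le j\le T$ and $1\le k\le r$,
\begin{equation}\label{window}
\begin{aligned}
|\pr(F(g_i)-F(g_j)-(j-i)b)|&\le M,\\
|F(g_i)-F(g_j)-(j-i)b|&\le C\eta(j-i)+M,\\
\log\|B_k(\sigma^ix,j-i)\|&\le(\lambda_k(b)+C\eta)(j-i)+M.
\end{aligned}
\end{equation}
Let $Z_T$ be the set of $x$ for which some $g_0$ satisfies \eqref{window}. These conditions depend only on the $R_c$-component of $g_0$, so $Z_T$ is compact. Also $\sigma Z_T\subset Z_{T-1}$. Thus $Z=\bigcap_TZ_T$ is nonempty, compact and invariant.

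Put $t'=\max(t-\eps,0)/(1+\eps)$. Stop the construction when the length first exceeds $T$. Each outcome has probability at most $e^{-t'T}$, so the points of $Z_T$ have at least $\mathrm{const}\cdot e^{t'T}$ prefixes of length $T$. For fixed $n$ and large $T'$, the sets $Z_{T'}$ and $Z$ have the same prefixes of length $n$. Cutting long prefixes into pieces of length $n$, we conclude that $\htop(Z)\ge t'$. Let $\mu$ be an ergodic measure on $Z$ with $h_\mu(\sigma)\ge t'-\eps$.

Take a $\mu$-typical point $x\in Z$ and a corresponding $g_0$. Apply Oseledets' theorem to the duals of the cocycles $\rho_\lambda\circ A$, and use \eqref{norms}. It follows that $a=\lim\frac1n(F(g_0)-F(g_n))$ exists, and that $\lambda(a)$ is a Lyapunov exponent of $\rho_\lambda\circ A$ for every dominant weight $\lambda$. By \eqref{window},
$$\pr(a-b)=0,\qquad|a-b|\le C\eta,\qquad\lambda_k(a)\le\lambda_k(\kappa(\mu))\le\lambda_k(b)+C\eta.$$
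So both $a$ and $\kappa(\mu)$ are within $O(\eta)$ of $b$. For small $\eta$, \eqref{gap} forces $\nu_i(a)=\nu_i(\kappa(\mu))$ for all $i$. Hence $\pr(\kappa(\mu)-b)=0$. Since $\kappa(\mu)-b\in\fw$, we get $\kappa(\mu)=b$. Finally let $\eps\to0$ and $t\to H(b)$.
\end{proof}

\section{Proofs of the Theorems}

\subsection{Proof of Theorems \ref{main} and \ref{repeller}}

We pass to the cocycle of Lemma \ref{hull}. Let $h_{\mathrm{erg}}(\alpha)$ be the right side of the formula in part (1). We have
$$h(\alpha)\le h_{\mathrm{erg}}(\alpha)\le\max\{H(b):b\in K,\ b^\downarrow=\alpha\}\le h(\alpha).$$
The first inequality follows from Theorem \ref{closing} and the variational principle on $\Lambda$. The second follows from $\chi(\mu)=\kappa(\mu)^\downarrow$ and the compactness of $\cK$. The third is Proposition \ref{lower}.

This proves part (2) and the formula in part (1). In particular $L=K^\downarrow$ is closed. It contains the Lyapunov vectors of periodic orbits, and these are dense in it by Theorem \ref{closing}. Part (3) follows from parts (1) and (2) and Proposition \ref{exact}. \qed

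\medskip
For Corollary \ref{interval}, note that $\beta\mapsto\beta^\downarrow$ is continuous, and linear on each of $d!$ closed convex cones covering $\R^d$. The set $\{\chi_k(\mu)\}$ contains the image of the connected set $K\setminus\partial K$ under $\beta\mapsto\beta^\downarrow_k$, and it lies in the closure of this image. So it is an interval.

For Theorem \ref{repeller}, pull the tangent bundle back to a cover $\Sigma$. It has a H\"older trivialization, because $\Sigma$ is totally disconnected. Then $Df$ becomes a H\"older matrix cocycle with the same exponents, and Lemma \ref{cover} and Theorem \ref{main} apply. \qed

\subsection{Proof of Theorem \ref{generic}}

We may assume that $\Sigma$ is infinite. Put $a_k(\mu)=\chi_1(\mu)+\dots+\chi_k(\mu)$, the top exponent of $\wedge^kA$. We impose two countable families of generic conditions.

\smallskip
(G1) \emph{At each periodic point $p$, the return matrix has simple eigenvalues. Two of them have equal modulus only if they are complex conjugate, and then their ratio is not a root of unity.}

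\smallskip
This is a residual condition, since the return matrix is a continuous open function of $A$. It implies that the eigenvalues of maximal modulus in $\wedge^k\R^d$ span a line or a plane which is irreducible under every power of the return map.

Now consider a non-periodic two-sided admissible sequence that is periodic near $-\infty$ and near $+\infty$. It defines points $z_n\in\Sigma$ with $\sigma z_n=z_{n+1}$. They approach a periodic orbit $p$ as $n\to-\infty$, and lie on a periodic orbit $q$ for large $n$. In $\wedge^k\R^d$ define
\begin{align*}
E^u&=\{v:\ \limsup\tfrac1n\log|\wedge^kA(z_{-n},n)^{-1}v|\le-a_k(p)\},\\
E^s&=\{v:\ \limsup\tfrac1n\log|\wedge^kA(z_0,n)v|<a_k(q)\}.
\end{align*}
Dominated splittings persist near a periodic orbit and under perturbation \cite[Appendix B]{BDV}. Hence $\dim E^u$ is the multiplicity of the top exponent at $p$, and $E^s$ is a proper subspace. Both spaces depend continuously on $A$ on the open dense set where the multiplicities at $p$ and $q$ are locally constant.

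\smallskip
(G2) \emph{For every such sequence and every $k$, we have $E^u\not\subset E^s$.}

\smallskip
Each of these conditions is open in that set. To see that it is dense, shift the indices so that $z_0$ is not periodic. Replace $A$ by $Ag$ on a cylinder that contains $z_0$ and is disjoint from the closure of $\{z_n:n\ne0\}$. This preserves $E^u$ and replaces $E^s$ by $(\wedge^kg)^{-1}E^s$. Since $\wedge^k\R^d$ is an irreducible representation of $GL(d,\R)$, the condition holds for all $g$ outside a proper algebraic subset.

\smallskip
Let $A$ satisfy (G1) and (G2), and let $\pi$ be the cover given by Lemma \ref{hull}. Let $U$ be a real invariant H\"older subbundle of $\wedge^k(A\circ\pi)$. Suppose that its top exponent at a periodic orbit $p$ of the cover equals $a_k(p)$. We claim that the same holds at every other periodic orbit $q$.

By (G1), $U(p)$ contains the whole top eigenspace. Join $p$ to $q$ by a two-sided sequence in the cover whose projection is not periodic. The space $E^u$ defined for the restriction to $U$ has the same dimension as for the full cocycle. So $E^u\subset U$ along this sequence. By (G2), $U$ is not contained in $E^s$, which proves the claim.

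A composition series of the $G$-module $\wedge^k\C^d$ gives invariant H\"older subbundles $0=U_0\subset U_1\subset\cdots$ of the complexified cocycle. By Lemma \ref{bundle}, $U_j+\overline{U_j}$ is the complexification of a real invariant H\"older subbundle, and it has the same top exponents as $U_j$. So the least $j$ for which $U_j$ has top exponent $a_k(p)$ does not depend on $p$. Let $\omega_k$ be the highest weight of the $j$th composition factor. By Lemma \ref{label},
$$a_k(p)=\omega_k(\kappa(p))\qquad\text{for all periodic orbits } p.$$

Every $\kappa(\mu)$ is a limit of vectors $\kappa(p)$. Indeed, apply Theorem \ref{closing} to $\bigoplus_{i=1}^re^{iM}B_i$, with $M$ so large that the top exponent of each summand is a fixed coordinate of the Lyapunov vector. Hence $a_k(\mu)=\omega_k(\kappa(\mu))$ for all ergodic $\mu$.

The function $b\mapsto b^\downarrow_1+\dots+b^\downarrow_k-\omega_k(b)$ is convex and nonnegative, and it vanishes at every $\kappa(\mu)$. So it vanishes on $K$, for each $k$. Thus $b\mapsto b^\downarrow$ is affine on $K$. It agrees with one permutation of the coordinates on a relatively open subset of $K$, and hence on all of $K$. After applying this permutation we have $K=L$, $H=h|_L$ and $\kappa(\mu)=\chi(\mu)$. The Legendre formula is Fenchel duality for $\cK$. \qed

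\subsection{Proof of Theorem \ref{example}}

Call the positions of the symbol $0$ in a sequence \emph{markers}, and number them consecutively. Let $n_k\in\{0,1,\dots,\infty\}$ be the number of symbols between markers $k$ and $k+1$, with $n_k=\infty$ if one of them does not exist. Put $a_k=4^{-n_k}$. Marker $k$ is \emph{good} if $7\le n_{k-1}<\infty$ and $n_k=n_{k-1}+1$. Otherwise it is \emph{bad}.

A step from a good marker $k$ to marker $k+1$ has weight $2^{-n_k}$, and a step to marker $k-1$ has weight $4\cdot2^{-n_k}$. The weight of a path is the product of the weights of its steps. Put $p_k=1$ at bad markers. At a good marker let $p_k$ be the total weight of the paths that start there and stop at the first bad marker they reach. Then $0\le p_k\le1$, and $p_k=2^{-n_k}(p_{k+1}+4p_{k-1})$ at good markers. Define
$$V_k=\begin{cases}2^{-n_k}&\text{if marker $k$ is good},\\ a_kp_{k+1}+a_{k-1}p_{k-1}&\text{if marker $k$ is bad},\end{cases}$$
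where terms with an infinite gap are omitted. At every marker we then have
\begin{equation}\label{jacobi}
a_kp_{k+1}+a_{k-1}p_{k-1}=V_kp_k.
\end{equation}
Let
$$A(x)=\begin{pmatrix}4&0\\0&1/4\end{pmatrix}\ \text{ if } x_0\ne0,\qquad A(x)=\begin{pmatrix}V_k&-1\\1&0\end{pmatrix}\ \text{ if position $0$ is marker $k$}.$$
For any solution of \eqref{jacobi}, the cocycle sends the vector $(p_k,a_{k-1}p_{k-1})$ at marker $k$ to the vector $(p_{k+1},a_kp_k)$ at marker $k+1$.

\smallskip
\emph{H\"older continuity.} Let $x,y$ agree on $[-4M,4M]$, with $x_0=0$. If there is no other marker in $[-M,M]$, both values of $V$ are at most $2^{1-M}$. Otherwise the marker at position $0$ is good for both sequences or bad for both. If it is good, the values of $V$ agree.

If it is bad, $V$ is a sum over paths, with a first step of weight $a_k$ or $a_{k-1}$. The paths that stay in $[-M,M]$, and their weights, are the same for $x$ and $y$. A first step of length $l$ has weight at most $2\cdot2^{-l/2}$. A later step of length $l$ has weight at most $\frac14\cdot2^{-l/2}$, because the gaps next to a good marker are at least $7$. There are at most $2^j$ paths with $j$ steps. So the paths that leave $[-M,M]$ have total weight $O(2^{-M/2})$. Hence $A$ is H\"older.

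\smallskip
\emph{Ergodic measures.} If $\mu$ gives no mass to the symbol $0$, its top exponent is $\log4$. Otherwise a typical sequence has markers in both directions. Not all of them are good, since the gaps cannot decrease forever in the past. By recurrence, bad markers occur at arbitrarily large positive and negative times.

At a bad marker the vector $(p_k,a_{k-1}p_{k-1})$ has norm in $[1,\sqrt2]$. If the top exponent were positive, Oseledets' theorem would make every nonzero vector grow exponentially in the future or in the past. So the top exponent is $0$.

\smallskip
\emph{The level set.} Consider the sequences with marker $0$ at position $0$ and with $n_k=k+7$ for $k\ge0$. All markers $k\ge1$ are good, and there \eqref{jacobi} reads $p_{k+1}=2^{n_k}p_k-4p_{k-1}$. Every solution satisfies $|p_{k+1}|\le(2^{n_k}+4)\max(|p_k|,|p_{k-1}|)$. The solution with $p_0=0$ and $p_1=1$ satisfies $p_{k+1}\ge(2^{n_k}-4)p_k$.

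Let $t_k\sim k^2/2$ be the position of marker $k$. It follows that $\log\|A(x,t_k)\|=t_k\log2+O(k)$. Since $t_{k+1}-t_k=O(k)$, all these sequences lie in $E(\log2,-\log2)$. Their markers have density zero and their other symbols are free in $\{1,2\}$. So they form a set of entropy at least $\log2$. \qed

\end{document}
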